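\documentclass[10pt]{amsart}

\usepackage{enumerate}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb{C}}}
\def\D{{\mathbb{D}}}
\def\T{{\mathbb{T}}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\artanh{\operatorname{artanh}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ab}[1]{\lvert #1\rvert}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Isometries between Teichm\"uller spaces]{Isometries between Teichm\"uller spaces \\ of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all distance preserving bijections between infinite-dimensional Teichm\"uller spaces.
Each of them is induced by a quasiconformal homeomorphism, possibly orientation reversing, between the underlying Riemann surfaces.
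In particular, the isometry group of the universal Teichm\"uller space is the group of quasisymmetric homeomorphisms of the circle.
This is Royden's isometry theorem for surfaces which are not of finite type, and it removes the assumption of holomorphy from a theorem of V. Markovic.
\end{abstract}
\maketitle
\thispagestyle{empty}

\section{Introduction}
In 1971, Royden \cite{Ro} proved that the Teichm\"uller space of a closed surface of genus at least two has only the obvious isometries, namely those which come from homeomorphisms of the surface.
Earle and Kra \cite{EK} treated surfaces with finitely many punctures, and Ivanov \cite{I} later gave a proof based on the complex of curves.
The Teichm\"uller metric coincides with the Kobayashi metric, so every biholomorphic mapping is an isometry.
Hence Royden's theorem determines the biholomorphic automorphisms as well.
If a Riemann surface $X$ is not of finite conformal type, then its Teichm\"uller space $T(X)$ is infinite-dimensional, and the work on this case has concentrated on biholomorphic mappings.
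Earle and Gardiner \cite{EG} reduced their classification to that of complex linear isometries between the spaces $Q(X)$ of integrable holomorphic quadratic differentials.
After the solution for surfaces of finite genus by Lakic \cite{L1}, Markovic \cite{Ma} solved this linear problem in general.
Thus every biholomorphic mapping between infinite-dimensional Teichm\"uller spaces is induced by a quasiconformal homeomorphism.
This leaves the metric form of Royden's theorem: is the same true, up to orientation, for a bijection which is only assumed to preserve distances?
To our knowledge, the answer has not been known for any infinite-dimensional Teichm\"uller space, including the universal one.\smallskip

We answer this question in the affirmative for all such spaces (Theorem \ref{thm-T}).
There are two obstacles.
The first is that an isometry is not known to be differentiable.
The space $T(X)$ is locally bi-Lipschitz equivalent to $\ell^{\infty}$ \cite{F}, and its distance function fails to be differentiable \cite{EL}, so theorems of Myers--Steenrod type do not apply.
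The second is that an isometry of a Kobayashi metric can mix holomorphic and antiholomorphic behavior, as $(s,t)\mapsto (s,\bar{t})$ does on the bidisk.
Earle and Li \cite{EL} showed that $T(X)$ contains isometric holomorphic copies of the infinite-dimensional polydisk.
In particular, Antonakoudis' theorem \cite{A}, by which isometric disks in finite-dimensional Teichm\"uller spaces are holomorphic or antiholomorphic, is false in our setting.\smallskip

Our first step takes a cue from Mori's work \cite{Mo} on projection lattices of von Neumann algebras, which builds on an idea of Geh\'er and \v{S}emrl \cite{GS}.
The metric there is also of $L^{\infty}$ type, and geodesics are far from unique.
Mori singles out special pairs of projections by a condition on the geodesics through their midpoints.
An isometry has to preserve these pairs, and it thereby induces isometries of simpler spaces, which turn out to be real linear.
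The resulting local alternatives are matched by passing from one special pair to another, and a global theorem finishes the proof.
Our proof has a similar outline.
The special pairs are now the \emph{Strebel pairs}, the simpler spaces are the spaces $Q(X)$, and Markovic's theorem takes the place which Dye's theorem has in \cite{Mo}.
The closest earlier result for the first step is due to Earle and Li \cite{EL}, who characterized Strebel pairs by the uniqueness of the complete geodesic through them.
We use a local criterion.\smallskip

In Section \ref{open}, we prove that every surjective isometry between connected open subsets of Teichm\"uller spaces of dimension at least three is holomorphic or antiholomorphic (Theorem \ref{thm-O}).
We first describe Strebel pairs in terms of the distance.
Then we use distance functions as coordinates, as in the classical Myers--Steenrod argument, and obtain a real linear isometry between spaces of quadratic differentials at every point.
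We show that such a mapping is complex linear or conjugate linear, and that the alternative does not depend on the point.

In Section \ref{global}, we deduce Theorem \ref{thm-T}.
We also show that the metric of an arbitrarily small ball determines the Riemann surface at its center, and we give some examples.

\section{Isometries between open subsets}\label{open}
We refer to \cite{GL} and \cite{N} for the basic theory.
All Riemann surfaces are connected and are covered by the unit disk $\D$.
The symbol $L^{\infty}(X)$ denotes the space of bounded measurable Beltrami differentials on $X$, and $L^1(X)$ denotes the space of integrable measurable quadratic differentials.
The holomorphic ones form a closed subspace $Q(X)\subset L^1(X)$.
For $\mu\in L^{\infty}(X)$ and $\varphi\in L^1(X)$, put
\[
\pr{\mu}{\varphi}:=\Re\int_X\mu\varphi,\qquad
\nm{\mu}_*:=\sup\{\pr{\mu}{\varphi}\mid \varphi\in Q(X),\ \nm{\varphi}=1\}.
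\]

If $\nm{\mu}_{\infty}<1$, then $g^{\mu}$ denotes a quasiconformal homeomorphism of $X$ with Beltrami coefficient $\mu$, and $[\mu]\in T(X)$ denotes its class.
Here homotopies are taken relative to the ideal boundary.
A point $x\in T(X)$ is represented by a marked surface $X_x$, and two points $x,y$ determine a class $\mathcal{C}(x,y)$ of quasiconformal homeomorphisms from $X_x$ onto $X_y$.
The least maximal dilatation in this class is $e^{2d(x,y)}$, where $d$ is the Teichm\"uller distance.
The change of base point is a biholomorphic isometry from $T(X)$ onto $T(X_x)$ which sends $x$ to $0$.
We use it freely when we work near $x$.\smallskip

The aim of this section is to prove the following theorem.
\begin{theorem}\label{thm-O}
Let $X, Y$ be Riemann surfaces with $3\leq \dim_{\C} T(X)\leq\infty$.
Let $U\subset T(X)$ and $V\subset T(Y)$ be connected open subsets, and let $f\colon U\to V$ be a surjective isometry.
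Then $f$ is holomorphic or antiholomorphic.
\end{theorem}

We need three groups of classical facts, all of which hold for arbitrary $X$.
\begin{enumerate}[(F1)]
\item Every point of $T(X)$ has an \emph{extremal} representative $\mu$, that is, one which satisfies $d(0,[\mu])=\artanh\nm{\mu}_{\infty}$.
A coefficient $\mu$ is extremal if and only if $\nm{\mu}_*=\nm{\mu}_{\infty}$ (Hamilton, Krushkal, Reich and Strebel).
If $\nm{\mu}_*=\nm{\mu}_{\infty}=1$, then $t\mapsto[t\mu]$ is a holomorphic isometric embedding of $\D$, with its Poincar\'e distance, into $T(X)$.
For a unit vector $q\in Q(X)$, we write $c_q(t):=[t\bar{q}/\ab{q}]$.
\item (Reich--Strebel inequalities \cite{RS}, \cite[Chapter 4]{GL})
For a unit vector $\varphi\in Q(X)$ and $\nm{\mu}_{\infty}<1$, put
\[
I(\mu,\varphi):=\int_X\frac{\bigl\lvert 1+\mu\varphi/\ab{\varphi}\bigr\rvert^2}{1-\ab{\mu}^2}\,\ab{\varphi}.
\]
Then $I(\mu,-\varphi)^{-1}\leq e^{2d(0,[\mu])}\leq \sup_{\nm{\psi}=1}I(\mu,\psi)$.
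In particular,
\begin{equation}\label{inf}
d(0,[\mu])\leq\nm{\mu}_*+O(\nm{\mu}_{\infty}^2)\quad\text{as }\mu\to0.
\end{equation}
\item The Bers embedding $\Phi$ maps $T(X)$ biholomorphically onto a bounded open subset of a Banach space of holomorphic functions on the lower half-plane, with a weighted supremum norm.
It is locally bi-Lipschitz, and $\mu\mapsto[\mu]$ has a local holomorphic section through $0$.
We call a function of the form $h(x)=\Phi(x)(\zeta)$ a \emph{Bers coordinate}.
For every such $h$ and every $x$, the variational formula for $\Phi$ gives $\varphi\in Q(X_x)$ such that
\[
h([\mu])=h(x)+\int_{X_x}\mu\varphi+o(\nm{\mu}_{\infty}),\quad \mu\in L^{\infty}(X_x).
\]
\end{enumerate}

Two distinct points $x,y\in T(X)$ form a \emph{Strebel pair} if some element of $\mathcal{C}(x,y)$ has maximal dilatation less than $e^{2d(x,y)}$ outside a compact set.
This relation is symmetric, as we see by taking inverses.
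Lakic \cite{L2} proved that, for each $x$, the points which form a Strebel pair with $x$ constitute an open dense subset of $T(X)$.

A sequence of unit vectors $\varphi_n\in Q(X)$ is \emph{maximizing} for $\mu$ if $\pr{\mu}{\varphi_n}\to\nm{\mu}_*$, and it is \emph{degenerate} if it converges to $0$ locally uniformly.
We call a unit vector $q\in Q(X)$ a \emph{Strebel differential} if $\bar{q}/\ab{q}$ has no degenerate maximizing sequence.
This property is unchanged when $q$ is multiplied by a scalar of modulus one.
The next lemma is essentially known (see \cite{St}, \cite{EL} and \cite{L2}), and we include the short arguments.

\begin{lemma}\label{lem-S}
\begin{enumerate}[$(a)$]
\item Suppose that $m:=\nm{\mu}_*>0$ and that $\mu$ has no degenerate maximizing sequence.
Then all maximizing sequences converge in norm to one Strebel differential $q$.
If $\nm{\mu}_{\infty}=m$, then $\mu=m\bar{q}/\ab{q}$.
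\item Let $\mu\neq0$ be extremal.
Then $(0,[\mu])$ is a Strebel pair if and only if $\mu$ has no degenerate maximizing sequence.
\item The real linear span of the Strebel differentials is dense in $Q(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ By the Hahn--Banach theorem, we may assume $\nm{\mu}_{\infty}=m$.
Every maximizing sequence has a subsequence $(\varphi_n)$ which converges locally uniformly to some $q\in Q(X)$.
Dominated convergence, applied to $\ab{\varphi_n}-\ab{\varphi_n-q}$, gives $\nm{\varphi_n-q}\to1-\nm{q}$.
If $\nm{q}<1$, then the inequality $\pr{\mu}{q}\leq m\nm{q}$ shows that the degenerate sequence $(\varphi_n-q)/\nm{\varphi_n-q}$ is maximizing, a contradiction.
Thus $\varphi_n\to q$ in norm and $\pr{\mu}{q}=m$, which forces $\mu=m\bar{q}/\ab{q}$.
This equation determines the unit vector $q$, because a meromorphic function which is positive almost everywhere is constant.\medskip

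\noindent
$(b)$ The ``only if'' part is Strebel's frame mapping theorem \cite{St}, \cite[Chapter 4]{GL}.
Suppose that $\mu$ has no degenerate maximizing sequence, and put $k:=\nm{\mu}_{\infty}$.
For a compact set $E\subset X$, put $\mu_E:=\mu\chi_{X\setminus E}$.
If $\nm{\mu_E}_*=k$ held for all $E$, an exhaustion of $X$ would produce a degenerate maximizing sequence.
Hence $\nm{\mu_E}_*<k$ for some $E$.
By (F1), the class of $g^{\mu_E}$ contains a mapping $g$ onto the same surface whose coefficient has norm less than $k$.
The mapping $g^{\mu}\circ(g^{\mu_E})^{-1}$ is conformal outside a compact set.
Therefore $g^{\mu}\circ(g^{\mu_E})^{-1}\circ g$ shows that $(0,[\mu])$ is a Strebel pair.\medskip

\noindent
$(c)$ Otherwise, there exists $\mu$ with $\nm{\mu}_{\infty}=\nm{\mu}_*=1$ and $\pr{\mu}{q}=0$ for every Strebel differential $q$.
If $E$ is a sufficiently large compact set, then $\mu':=\mu-\mu_E/2$ satisfies $\nm{\mu'}_*>1/2$.
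Since $\ab{\mu'}\leq1/2$ outside $E$, no maximizing sequence for $\mu'$ is degenerate.
By $(a)$, some Strebel differential $q$ satisfies
$\nm{\mu'}_*=\pr{\mu'}{q}=-\pr{\mu_E}{q}/2\leq1/2$.
This is a contradiction.
\end{proof}

Thus $(0,y)$ is a Strebel pair exactly when $y=c_q(k)$ for a Strebel differential $q$ and some $0<k<1$.\smallskip

Let $u$ be a real function defined near $x\in T(X)$.
We say that $u$ has \emph{differential} $\varphi\in Q(X_x)$ at $x$ if $u([\mu])=u(x)+\pr{\mu}{\varphi}+o(\nm{\mu}_{\infty})$ for $\mu\in L^{\infty}(X_x)$.
In this case,
\begin{equation}\label{slope}
\ab{u}_x:=\limsup_{z\to x}\frac{\ab{u(z)-u(x)}}{d(x,z)}=\nm{\varphi}.
\end{equation}
Indeed, extremal representatives of $z$ give the inequality $\leq$, and the coefficients $t\bar{\varphi}/\ab{\varphi}$ give the opposite one.
Note that the seminorm $\ab{\cdot}_x$ is defined by the metric alone.

The following estimates concern the distance from an arbitrary point.

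\begin{lemma}\label{lem-E}
Let $0\neq y\in T(X)$, let $g\colon X_y\to X$ be an extremal element of $\mathcal{C}(y,0)$ with Beltrami coefficient $\nu$, and put $G(\mu):=d(y,[\mu])$.
There exist a constant $C$ and elements $\theta_{\varphi}\in L^1(X)$, indexed by the unit vectors $\varphi\in Q(X_y)$, with the following properties.
\begin{enumerate}[$(a)$]
\item We have $\nm{\theta_{\varphi}-\theta_{\psi}}\leq C\nm{\varphi-\psi}$, and $\int_{g(E)}\ab{\theta_{\varphi}}\leq C\int_E\ab{\varphi}$ for every measurable set $E\subset X_y$.
\item If $\nm{\mu}_{\infty}\leq1/2$, then
\[
G(\mu)\leq\sup_{\nm{\varphi}=1}\Bigl(\frac12\log I(\nu,\varphi)+\pr{\mu}{\theta_{\varphi}}\Bigr)+C\nm{\mu}_{\infty}^2.
\]
\item Let $(\varphi_n)$ be a maximizing sequence for $\nu$, and put $\sigma_n:=-\theta_{-\varphi_n}$.
Then there exist numbers $\varepsilon_n\to0$ such that
\[
G(\mu)\geq G(0)-\varepsilon_n+\pr{\mu}{\sigma_n}-C\nm{\mu}_{\infty}^2\quad\text{whenever }\nm{\mu}_{\infty}\leq1/2.
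\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $k:=\nm{\nu}_{\infty}=\nm{\nu}_*$.
The coefficient of $g^{\mu}\circ g$ is
\[
\nu_{\mu}=\frac{\nu+\mu^g}{1+\bar{\nu}\mu^g},\qquad\text{where }\ \mu^g:=(\mu\circ g)\,\overline{\partial g}/\partial g,
\]
and $G(\mu)$ is the distance from the base point of $T(X_y)$ to $[\nu_{\mu}]$.
For complex numbers $a,b$ with $\ab{a}\leq k$ and $\ab{b}\leq1/2$, put
\[
J(a,b):=\frac{\ab{1+w}^2}{1-\ab{w}^2},\qquad w:=\frac{a+b}{1+\bar{a}b}.
\]
The function $J$ is smooth and lies between two positive constants.
Write $J(a,b)=J(a,0)+\Re(A(a)b)+O(\ab{b}^2)$ with a smooth function $A$.
Since $I(\nu_{\mu},\varphi)$ is the integral of $J(\nu\varphi/\ab{\varphi},\mu^g\varphi/\ab{\varphi})\ab{\varphi}$, we obtain
\[
\frac12\log I(\nu_{\mu},\varphi)=\frac12\log I(\nu,\varphi)+\pr{\mu^g}{\eta_{\varphi}}+O(\nm{\mu}_{\infty}^2),\qquad
\eta_{\varphi}:=\frac{A(\nu\varphi/\ab{\varphi})\,\varphi}{2I(\nu,\varphi)},
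\]
uniformly in $\varphi$.
Quasiconformal mappings preserve null sets.
Hence a change of variables gives $\theta_{\varphi}\in L^1(X)$ with $\pr{\mu^g}{\eta_{\varphi}}=\pr{\mu}{\theta_{\varphi}}$ for all $\mu$.
The passage from $\eta_{\varphi}$ to $\theta_{\varphi}$ is linear and isometric, and it sends the measure $\ab{\eta_{\varphi}}$ to its image under $g$.
The expressions $A(\nu\varphi/\ab{\varphi})\varphi$ and $J(\nu\varphi/\ab{\varphi},0)\ab{\varphi}$ are positively homogeneous in the value of $\varphi$ and smooth away from $0$.
So they are Lipschitz in this value, uniformly on $X_y$.
This proves $(a)$.

The upper bound in (F2) now gives $(b)$.
If $(\varphi_n)$ is maximizing, then the integral of $\bigl\lvert k-\nu\varphi_n/\ab{\varphi_n}\bigr\rvert^2$ against $\ab{\varphi_n}$ is at most $2k^2-2k\pr{\nu}{\varphi_n}$, which tends to $0$.
Hence $I(\nu,-\varphi_n)\to(1-k)/(1+k)=e^{-2G(0)}$, and the lower bound in (F2) gives $(c)$.
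\end{proof}

We now recognize Strebel pairs from the metric.
The condition below says that the segment from $y$ to $x$ can be prolonged so that all points near $x$ lie between its ends up to an error of higher order.
The differentiability of the distance at Strebel pairs goes back to Earle \cite{E} in finite dimensions and to Lakic \cite{L2} in general.
The proof of the converse imitates \v{S}mulian's criterion for the differentiability of a dual norm.

\begin{proposition}\label{prop}
Let $U\subset T(X)$ be open and let $x,y\in U$ be distinct.
Then $(x,y)$ is a Strebel pair if and only if the following holds.\smallskip

\noindent\underline{Condition}\quad
There exists $y'\in U\setminus\{x\}$ such that
\[
d(y,z)+d(z,y')=d(y,y')+o(d(x,z))\quad\text{as }z\to x.
\]

\noindent
Moreover, if $y=c_q(k)$ with a Strebel differential $q\in Q(X_x)$ and $0<k<1$, then the function $d(y,\cdot)$ has differential $-q$ at $x$.
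\end{proposition}
\begin{proof}
We assume $x=0$ and use the notation of Lemma \ref{lem-E}.

Suppose that $y=c_q(k)$ as in the last assertion.
Then $(y,0)$ is a Strebel pair.
By Lemma \ref{lem-S}, we have $\nu=k\bar{\psi}/\ab{\psi}$ for a unit vector $\psi\in Q(X_y)$, and every maximizing sequence for $\nu$ converges to $\psi$ in norm.
We also have
\[
I(\nu,\varphi)=\frac{1+k^2+2\pr{\nu}{\varphi}}{1-k^2}\leq\frac{1+k}{1-k}=e^{2G(0)}.
\]
Fix $\delta>0$.
On the set where $\nm{\varphi-\psi}\geq\delta$, the number $\frac12\log I(\nu,\varphi)$ stays below $G(0)$ by a positive amount.
Since the $\theta_{\varphi}$ are bounded, this set does not affect the supremum in Lemma \ref{lem-E}$(b)$ when $\mu$ is small.
Hence $G(\mu)\leq G(0)+\pr{\mu}{\theta_{\psi}}+C\delta\nm{\mu}_{\infty}+C\nm{\mu}_{\infty}^2$ for small $\mu$.
On the other hand, Lemma \ref{lem-E}$(c)$ for the constant sequence $\psi$ gives $G(\mu)\geq G(0)-\pr{\mu}{\theta_{-\psi}}-C\nm{\mu}_{\infty}^2$.
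As $\delta$ is arbitrary, it follows that $-\theta_{-\psi}=\theta_{\psi}=:\theta$ and
\[
G(\mu)=G(0)+\pr{\mu}{\theta}+o(\nm{\mu}_{\infty}).
\]
The triangle inequality and \eqref{inf} imply $\ab{\pr{\mu}{\theta}}\leq\nm{\mu}_*$ for all $\mu$.
By the Hahn--Banach theorem, we obtain $\theta\in Q(X)$ and $\nm{\theta}\leq1$.
Since $G(s\bar{q}/\ab{q})=G(0)-\artanh s$ for $0<s<k$, we have $\pr{\bar{q}/\ab{q}}{\theta}=-1$.
Thus $-\theta/q$ is positive almost everywhere and $\nm{\theta}=1$, that is, $\theta=-q$.
This proves the last assertion.

Take $s>0$ so small that $y':=c_q(-s)=c_{-q}(s)$ belongs to $U$.
Then $d(y',\cdot)$ has differential $q$ at $0$, and $d(y,0)+d(0,y')=d(y,y')$ by (F1).
Applying \eqref{slope} to the sum of the two distance functions, we obtain Condition.\medskip

Conversely, suppose that Condition holds and that $(y,0)$ is not a Strebel pair.
By Lemma \ref{lem-S}$(b)$, there exists a degenerate maximizing sequence for $\nu$.
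Let $\sigma_n$ and $\varepsilon_n$ be given by Lemma \ref{lem-E}$(c)$ for this sequence.
Let $\sigma'_m$ and $\varepsilon'_m$ be given by the same lemma for the point $y'$ and any maximizing sequence, and use a common constant $C$.
Condition implies $d(y,y')=d(y,0)+d(0,y')$.
For every $\varepsilon>0$ and every sufficiently small $\delta>0$, we therefore have
\[
\pr{\mu}{\sigma_n+\sigma'_m}\leq\varepsilon_n+\varepsilon'_m+\varepsilon\delta+2C\delta^2\quad\text{whenever }\nm{\mu}_{\infty}=\delta.
\]
Hence $\limsup_{n,m\to\infty}\nm{\sigma_n+\sigma'_m}\leq\varepsilon+2C\delta$.
As the right side can be made arbitrarily small, $(\sigma_n)$ is a Cauchy sequence in $L^1(X)$.
By Lemma \ref{lem-E}$(a)$ and degeneracy, it tends to $0$ in $L^1$ on every compact set.
Thus $\nm{\sigma_n}\to0$, and
\[
G(\mu)\geq G(0)-C\nm{\mu}_{\infty}^2\quad\text{whenever }\nm{\mu}_{\infty}\leq1/2.
\]
However, if $\mu_0$ is an extremal representative of $y$, then (F1) gives $G(s\mu_0/\nm{\mu_0}_{\infty})=G(0)-\artanh s$ for small $s>0$.
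This is a contradiction.
\end{proof}

For a Strebel pair $(x,y)$, let $q(x,y)\in Q(X_x)$ be the Strebel differential for which $d(y,\cdot)$ has differential $-q(x,y)$ at $x$.
With $x$ as the base point, we have
\begin{equation}\label{exp}
y=c_{q(x,y)}(\tanh d(x,y)).
\end{equation}

Let $f\colon U\to V$ be as in Theorem \ref{thm-O}.
By Proposition \ref{prop}, a pair $(x,y)$ in $U$ is a Strebel pair if and only if $(f(x),f(y))$ is.
This provides a substitute for the derivative of $f$.

\begin{lemma}\label{lem-L}
For every $x\in U$, there exists a surjective real linear isometry $L_x\colon Q(Y_{f(x)})\to Q(X_x)$ with the following property.
If a function $u$ has differential $\varphi$ at $f(x)$, then $u\circ f$ has differential $L_x\varphi$ at $x$.
In particular, $L_xq(f(x),f(y))=q(x,y)$ for every Strebel pair $(x,y)$ in $U$.
\end{lemma}
\begin{proof}
Since $U$ and $V$ are open, we have $\ab{u\circ f}_x=\ab{u}_{f(x)}$ for every function $u$ near $f(x)$.
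Let $y_1,\ldots,y_n\in U$ form Strebel pairs with $x$, and let $a_1,\ldots,a_n$ be real numbers.
Put $v:=-\sum_ja_j\,d(f(y_j),\cdot)$, so that $v\circ f=-\sum_ja_j\,d(y_j,\cdot)$.
By \eqref{slope},
\[
\Bigl\lVert\sum_ja_j\,q(f(x),f(y_j))\Bigr\rVert=\ab{v}_{f(x)}=\ab{v\circ f}_x=\Bigl\lVert\sum_ja_j\,q(x,y_j)\Bigr\rVert.
\]
Every Strebel differential on $X_x$ equals $q(x,y)$ for some $y\in U$, and the same is true for $Y_{f(x)}$ and $V$.
By Lemma \ref{lem-S}$(c)$, the assignment $q(f(x),f(y))\mapsto q(x,y)$ extends to a surjective real linear isometry $L_x$.

Suppose that $u$ has differential $\varphi$ at $f(x)$, and let $\varepsilon>0$.
Choose $v$ as above whose differential $\psi$ satisfies $\nm{\varphi-\psi}<\varepsilon$.
Then $v\circ f$ has differential $L_x\psi$, and $\ab{(u-v)\circ f}_x=\ab{u-v}_{f(x)}<\varepsilon$.
Since $d(x,[\mu])\leq\artanh\nm{\mu}_{\infty}$, we obtain
\[
\ab{u(f([\mu]))-u(f(x))-\pr{\mu}{L_x\varphi}}\leq3\varepsilon\nm{\mu}_{\infty}
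\]
for all sufficiently small $\mu$.
\end{proof}

Next we show that $L_x$ respects the complex structure up to conjugation.
Recovering a measure from the norm of an $L^1$ space is the method of Rudin's equimeasurability theorem \cite{Ru}, which Markovic \cite{Ma} applied to complex linear isometries.
We use its real form, the injectivity of the cosine transform \cite[Section 3.5]{Sc}:
an even finite measure $m$ on the unit sphere of a Euclidean space is determined by the function $v\mapsto\int\ab{\xi\cdot v}\,dm(\xi)$.

\begin{lemma}\label{lem-R}
Let $X,Y$ be Riemann surfaces with $\dim_{\C}Q(Y)\geq3$.
Then every real linear isometry $L\colon Q(Y)\to Q(X)$ is complex linear or conjugate linear.
\end{lemma}
\begin{proof}
Write $L=L_1+L_2$, where
\[
L_1\varphi:=\tfrac12(L\varphi-iL(i\varphi)),\qquad L_2\varphi:=\tfrac12(L\varphi+iL(i\varphi)).
\]
Then $L_1$ is complex linear and $L_2$ is conjugate linear.
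Suppose that both are nonzero.
Take a complex subspace $W\subset Q(Y)$ of dimension $3$ on which both are nonzero.
We identify the complex dual $W^*$ with the real dual of $W$ by $b\mapsto\Re b$, and we fix a Euclidean norm on it.

Fix nonzero elements $\varphi_0\in W$ and $\psi_0\in Q(X)$.
Let $Y_0\subset Y$ and $X_0\subset X$ be the complements of their zero sets.
For $r\in Y_0$ and $p\in X_0$, define $b_r,a_p,a'_p\in W^*$ by
\[
b_r(\varphi):=\frac{\varphi}{\varphi_0}(r),\qquad
a_p(\varphi):=\frac{L_1\varphi}{\psi_0}(p),\qquad
a'_p(\varphi):=\overline{\frac{L_2\varphi}{\psi_0}(p)}.
\]
The mapping $p\mapsto a_p$ is holomorphic, the mapping $p\mapsto a'_p$ is antiholomorphic, and neither is identically zero.
For $w\in\C$, the integral of $\ab{\Re\zeta w}$ over $\zeta$ in the unit circle $\T$ is a fixed multiple of $\ab{w}$.
Hence the equation $\nm{\varphi}=\nm{L\varphi}$ for $\varphi\in W$ reads
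\[
\int_{Y_0}\int_{\T}\ab{\Re\zeta b_r(\varphi)}\,\ab{d\zeta}\,\ab{\varphi_0}(r)
=\int_{X_0}\int_{\T}\ab{\Re(\zeta a_p+\bar{\zeta}a'_p)(\varphi)}\,\ab{d\zeta}\,\ab{\psi_0}(p).
\]
On each side, divide the functional by its norm and multiply the measure by this norm.
This exhibits both sides as cosine transforms of even finite measures on the unit sphere of $W^*$.
So the two measures coincide.
The first one is concentrated on the $\sigma$-compact cone $\Sigma:=\bigcup_{r\in Y_0}\C b_r$.
By Fubini's theorem, for almost every $p\in X_0$ we have
\begin{equation}\label{cone}
\zeta a_p+\bar{\zeta}a'_p\in\Sigma\quad\text{for almost every }\zeta\in\T.
\end{equation}

Suppose that \eqref{cone} holds and that $a_p,a'_p$ are linearly independent over $\C$.
Since $\dim W=3$, there exists $0\neq\varphi\in W$ with $a_p(\varphi)=a'_p(\varphi)=0$.
The vectors in \eqref{cone} span uncountably many distinct complex lines.
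Each of these lines has the form $\C b_r$, and it annihilates $\varphi$.
So $\varphi$ has uncountably many zeros, which is impossible.
Thus $a_p$ and $a'_p$ are linearly dependent for almost every $p$, and by continuity for every $p\in X_0$.

Take a disk in $X_0$ on which neither $a_p$ nor $a'_p$ vanishes.
On this disk, $p\mapsto\C a_p=\C a'_p$ is a mapping into the projective plane which is both holomorphic and antiholomorphic.
Hence it has a constant value $\C b$.
If $0\neq\varphi\in W$ satisfies $b(\varphi)=0$, then $L\varphi$ vanishes on the disk, so $L\varphi=0$.
This contradicts $\nm{L\varphi}=\nm{\varphi}$.
\end{proof}

We go back to Theorem \ref{thm-O}.
By Lemmas \ref{lem-L} and \ref{lem-R}, each $L_x$ is either complex linear or conjugate linear.
We call this alternative the \emph{type} of $x$.
Let $h$ be a Bers coordinate on $T(Y)$.
By (F3), the functions $\Re h$ and $\Im h$ have differentials $\varphi$ and $-i\varphi$ at $f(x)$ for some $\varphi$.
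If $L_x$ is complex linear, then Lemma \ref{lem-L} gives
\[
h(f([\mu]))=h(f(x))+\int_{X_x}\mu\,L_x\varphi+o(\nm{\mu}_{\infty}).
\]
If $L_x$ is conjugate linear, the same equation holds with $\bar{h}$ in place of $h$.
Composing with a local holomorphic section of $\mu\mapsto[\mu]$, we obtain the following:
\begin{equation}\label{diff}
\begin{gathered}
h\circ f\text{ is Fr\'echet differentiable at }x\text{, and its derivative}\\
\text{is complex linear or conjugate linear according to the type of }x.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-C}
All points of $U$ have the same type.
\end{lemma}
\begin{proof}
Suppose that $U$ contains the open ball of radius $\rho$ about $x$, and let $(x,y)$ be a Strebel pair with $d(x,y)<\rho$.
We first show that $x$ and $y$ have the same type.
Take $x$ and $f(x)$ as base points, and put $q:=q(x,y)$ and $q':=L_x^{-1}q$.
For $\zeta\in\T$ and $0<s<\tanh\rho$, the point $c_q(s\zeta)=c_{\bar{\zeta}q}(s)$ lies in $U$ and forms a Strebel pair with $x$.
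By \eqref{exp} and Lemma \ref{lem-L}, its image under $f$ is $c_{\psi}(s)$, where $\psi:=L_x^{-1}(\bar{\zeta}q)$.
Hence, on the disk $\ab{t}<\tanh\rho$,
\[
f(c_q(t))=
\begin{cases}
c_{q'}(t)&\text{if $L_x$ is complex linear,}\\
c_{q'}(\bar{t})&\text{if $L_x$ is conjugate linear.}
\end{cases}
\]
We have $y=c_q(k)$ for a positive number $k$ in this disk.
Assume that $x$ and $y$ have different types, and let $h$ be a Bers coordinate on $T(Y)$.
By the last formula and by \eqref{diff} at $y$, the derivative of $h\circ f\circ c_q$ at $k$ is both complex linear and conjugate linear.
So it vanishes.
Since $h$ is arbitrary, the derivative of $\Phi\circ c_{q'}$ vanishes at $k$.
This is impossible, because $c_{q'}$ is isometric and $\Phi$ is locally bi-Lipschitz.

Now let $x\in U$, and suppose that $U$ contains the ball of radius $3\rho$ about $x$.
Let $d(x,x')<\rho$.
By Lakic's theorem, the ball of radius $\rho$ about $x$ contains a point $y$ which forms Strebel pairs with both $x$ and $x'$.
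Then $d(x',y)<2\rho$, and $U$ contains the ball of radius $2\rho$ about $x'$.
By the first part, $x$, $y$ and $x'$ have the same type.
Thus the type is locally constant, and $U$ is connected.
\end{proof}

Suppose that every $L_x$ is complex linear.
By \eqref{diff}, the function $h\circ f$ is holomorphic on $U$ for every Bers coordinate $h$.
The mapping $\Phi\circ f$ is bounded, and suitable multiples of the point evaluations form a norming family of functionals on its target space.
By the Cauchy estimates, $\Phi\circ f$ is holomorphic, and so is $f$.
If every $L_x$ is conjugate linear, the same argument shows that $f$ is antiholomorphic.
The proof of Theorem \ref{thm-O} is finished.$\hfill\Box$

\section{Isometries between Teichm\"uller spaces}\label{global}
In this section, $X^*$ denotes the mirror image of a Riemann surface $X$, and $j\colon X\to X^*$ denotes the canonical anticonformal mapping.
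A quasiconformal homeomorphism $g\colon Y\to X$ induces a biholomorphic isometry from $T(X)$ onto $T(Y)$, which sends a marking $w\colon X\to Z$ to $w\circ g$.
We also allow $g$ to reverse orientation.
In that case $g$ induces an antiholomorphic isometry, which sends $w$ to $j\circ w\circ g\colon Y\to Z^*$.
We call the mappings of these two kinds \emph{geometric}.

\begin{theorem}\label{thm-T}
Let $X,Y$ be Riemann surfaces, and suppose that $T(X)$ is infinite-dimensional.
Then every surjective isometry $f\colon T(X)\to T(Y)$ is geometric.
\end{theorem}

Markovic proved the following theorem for all surfaces of nonexceptional type.
We state it in the case which we need.

\begin{theorem}[Markovic \cite{Ma}]\label{thm-M}
Let $X,Y$ be Riemann surfaces whose Teichm\"uller spaces are infinite-dimensional.
\begin{enumerate}[$(a)$]
\item Every surjective complex linear isometry from $Q(Y)$ onto $Q(X)$ has the form $\varphi\mapsto\lambda\alpha^*\varphi$, where $\lambda\in\T$ and $\alpha\colon X\to Y$ is a conformal homeomorphism.
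\item Every biholomorphic mapping from $T(X)$ onto $T(Y)$ is induced by an orientation preserving quasiconformal homeomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-T}]
By Lemma \ref{lem-L}, the space $T(Y)$ is also infinite-dimensional.
By Theorem \ref{thm-O}, $f$ is holomorphic or antiholomorphic.
In the second case, we compose $f$ with the geometric mapping $T(Y)\to T(Y^*)$ induced by $j^{-1}$.
Since compositions and inverses of geometric mappings are geometric, we may assume that $f$ is holomorphic.
Theorem \ref{thm-O} applies to $f^{-1}$ as well, and $f^{-1}$ cannot be antiholomorphic because $f^{-1}\circ f$ is the identity.
Thus $f$ is biholomorphic, and Theorem \ref{thm-M}$(b)$ applies.
\end{proof}

The surface can already be recovered from a small piece of the metric space.

\begin{theorem}\label{thm-B}
Let $X,Y$ be Riemann surfaces, and suppose that $T(X)$ is infinite-dimensional.
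For $x\in T(X)$ and $y\in T(Y)$, the following are equivalent.
\begin{enumerate}[$(a)$]
\item Some isometry from an open neighborhood of $x$ onto an open neighborhood of $y$ sends $x$ to $y$.
\item Some isometry from $T(X)$ onto $T(Y)$ sends $x$ to $y$.
\item The surface $X_x$ is conformally equivalent to $Y_y$ or to its mirror image.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications $(c)\Rightarrow(b)\Rightarrow(a)$ are immediate.
Assume $(a)$.
After restricting the isometry to a small ball, Lemmas \ref{lem-L} and \ref{lem-R} give a surjective isometry from $Q(Y_y)$ onto $Q(X_x)$ which is complex linear or conjugate linear.
Complex conjugation is a conjugate linear isometry from $Q((Y_y)^*)$ onto $Q(Y_y)$.
So $(c)$ follows from Theorem \ref{thm-M}$(a)$.
\end{proof}

We close with some special cases.

\begin{example}
Let $\mathrm{QS}$ be the group of all quasisymmetric homeomorphisms of $\T$, and let $\mathrm{M}\subset\mathrm{QS}$ consist of the boundary values of conformal and anticonformal automorphisms of $\D$.
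Both groups include orientation reversing elements.
The universal Teichm\"uller space $T(\D)$ is the space of cosets $\mathrm{M}w$, $w\in\mathrm{QS}$.
By Theorem \ref{thm-T}, its surjective isometries are exactly the right translations $\mathrm{M}w\mapsto\mathrm{M}wg$, $g\in\mathrm{QS}$.

This action is faithful.
Indeed, if $g$ acts trivially, then $wgw^{-1}\in\mathrm{M}$ for all $w\in\mathrm{QS}$.
If $g$ is not the identity, take a short arc which is disjoint from its image under $g$, and a nontrivial diffeomorphism $w$ supported in this arc.
Then $g$ and $wgw^{-1}$ are distinct elements of $\mathrm{M}$ which agree on an arc, which is impossible.
Hence the isometry group of $T(\D)$ is isomorphic to $\mathrm{QS}$.
\end{example}

\begin{example}
By Fletcher's theorem \cite{F}, any two infinite-dimensional Teichm\"uller spaces are locally bi-Lipschitz equivalent.
By Theorem \ref{thm-B}, they contain isometric nonempty open subsets only if the surfaces are quasiconformally equivalent up to orientation.
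For instance, the punctured disk is homeomorphic to an annulus of finite modulus, but no nonempty open subset of the Teichm\"uller space of one is isometric to an open subset of that of the other.
\end{example}

\begin{example}
If $X$ is the disk or the punctured disk, then all the surfaces $X_x$ are conformally equivalent, so the metric space $T(X)$ is homogeneous.
Let $X$ be any other surface for which $T(X)$ is infinite-dimensional.
Then $X$ has a simple closed geodesic.
Its hyperbolic length is a continuous function on $T(X)$, and it is not constant, as we see by inserting a long flat cylinder along the geodesic.
Since each surface has only countably many lengths of closed geodesics, the surfaces $X_x$ fall into uncountably many conformal classes.
By Theorem \ref{thm-B}, the pointed spaces $(T(X),x)$ fall into uncountably many local isometry classes.
\end{example}

\begin{thebibliography}{99}

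\bibitem{A} S.M. Antonakoudis, Isometric disks are holomorphic, \emph{Invent. Math.} \textbf{207} (2017), 1289--1299.

\bibitem{E} C.J. Earle, The Teichm\"uller distance is differentiable, \emph{Duke Math. J.} \textbf{44} (1977), 389--397.

\bibitem{EG} C.J. Earle and F.P. Gardiner, Geometric isomorphisms between infinite dimensional Teichm\"uller spaces, \emph{Trans. Amer. Math. Soc.} \textbf{348} (1996), 1163--1190.

\bibitem{EK} C.J. Earle and I. Kra, On isometries between Teichm\"uller spaces, \emph{Duke Math. J.} \textbf{41} (1974), 583--591.

\bibitem{EL} C.J. Earle and Z. Li, Isometrically embedded polydisks in infinite dimensional Teichm\"uller spaces, \emph{J. Geom. Anal.} \textbf{9} (1999), 51--71.

\bibitem{F} A. Fletcher, Local rigidity of infinite-dimensional Teichm\"uller spaces, \emph{J. London Math. Soc. (2)} \textbf{74} (2006), 26--40.

\bibitem{GL} F.P. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller theory}, Math. Surveys Monogr. \textbf{76}, Amer. Math. Soc., 2000.

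\bibitem{GS} G.P. Geh\'er and P. \v{S}emrl, Isometries of Grassmann spaces, II, \emph{Adv. Math.} \textbf{332} (2018), 287--310.

\bibitem{I} N.V. Ivanov, Isometries of Teichm\"uller spaces from the point of view of Mostow rigidity, in \emph{Topology, ergodic theory, real algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2 \textbf{202} (2001), 131--149.

\bibitem{L1} N. Lakic, An isometry theorem for quadratic differentials on Riemann surfaces of finite genus, \emph{Trans. Amer. Math. Soc.} \textbf{349} (1997), 2951--2967.

\bibitem{L2} N. Lakic, Strebel points, in \emph{Lipa's legacy}, Contemp. Math. \textbf{211} (1997), 417--431.

\bibitem{Ma} V. Markovic, Biholomorphic maps between Teichm\"uller spaces, \emph{Duke Math. J.} \textbf{120} (2003), 405--431.

\bibitem{Mo} M. Mori, Isometries between projection lattices of von Neumann algebras, \emph{J. Funct. Anal.} \textbf{276} (2019), 3511--3528.

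\bibitem{N} S. Nag, \emph{The complex analytic theory of Teichm\"uller spaces}, Wiley, 1988.

\bibitem{RS} E. Reich and K. Strebel, Extremal quasiconformal mappings with given boundary values, in \emph{Contributions to analysis}, Academic Press, 1974, 375--391.

\bibitem{Ro} H.L. Royden, Automorphisms and isometries of Teichm\"uller space, in \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Stud. \textbf{66} (1971), 369--383.

\bibitem{Ru} W. Rudin, $L^p$-isometries and equimeasurability, \emph{Indiana Univ. Math. J.} \textbf{25} (1976), 215--228.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge Univ. Press, 2014.

\bibitem{St} K. Strebel, On the existence of extremal Teichmueller mappings, \emph{J. Analyse Math.} \textbf{30} (1976), 464--480.

\end{thebibliography}

\end{document}
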